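\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\bB}{\mathbb B}
\newcommand{\bT}{\mathbb T}
\newcommand{\K}{\mathbf K}
\newcommand{\kk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\kt}{\mathfrak t}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
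\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Two-step nilpotent monodromy and Kobayashi pseudodistance]{Two-step nilpotent monodromy and the Kobayashi pseudodistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cao, Deng, Hacon and P\u aun proved that complex local systems on an $h$-special quasi-projective variety have virtually $2$-step nilpotent monodromy. We prove a form of this theorem with no hypothesis on the variety. Every smooth quasi-projective variety $X$ has a canonical fibration whose general fibers are separated by the Kobayashi pseudodistance, and along whose general fibers every complex local system on $X$ has virtually $2$-step nilpotent monodromy. In particular, their conclusion holds when the Kobayashi pseudodistance vanishes identically. For projective varieties we obtain the linear case of a conjecture of Campana.

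The main tool is a Bloch principle, with multiplicities, for varieties that are finite over a semi-abelian scheme.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main theorems}
Let $d_X$ be the Kobayashi pseudodistance of a smooth complex quasi-projective variety $X$. For projective $X$, Campana's conjectures \cite[\S\S7, 9]{Cam04} predict that $\pi_1(X)$ is virtually abelian when $d_X\equiv0$. On open varieties the Heisenberg group occurs, which leads to the following question.

\begin{question}
Let $\varrho:\pi_1(X)\to\GL_N(\C)$ be a representation. If $d_X\equiv 0$, is its image virtually $2$-step nilpotent? For arbitrary $X$, does this bound hold along the sets on which $d_X$ vanishes?
\end{question}

Our first theorem answers the second part at a general point, for all $X$ and all $\varrho$.

\begin{thmx}\label{A}
Let $X$ be a smooth complex quasi-projective variety. There are a dense Zariski open set $U\subset X$ and a smooth surjective morphism $c:U\to S$, with connected fibers that are closed in $X$, having the following properties.
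\begin{enumerate}
\item If $x\in U$, and $y\in X$ is not in the fiber through $x$, then $d_X(x,y)>0$.
\item For every fiber $F$ and every $\varrho:\pi_1(X)\to\GL_N(\C)$, the group $\varrho(\im[\pi_1(F)\to\pi_1(X)])$ is virtually $2$-step nilpotent. It is virtually abelian if $X$ is projective.
\item The quasi-Albanese map of every finite \'etale cover of a very general fiber is $\pi_1$-exact.
\end{enumerate}
\end{thmx}

See \S\ref{known} for $\pi_1$-exactness. Call a subset of $X$ \emph{null} if its $d_X$-diameter is zero. Write $x\sim y$ if $x$ and $y$ are joined by a finite chain of Zariski closures of null sets, each meeting the next. We say that $X$ is \emph{$K$-special} if the graph of $\sim$ is Zariski dense in $X\times X$.

If only images of entire curves are used as null sets, one gets the $h$-special varieties of \cite{CDY3}. Varieties with $d_X\equiv0$, which Campana calls $H$-special, are also $K$-special.

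\begin{thmx}\label{B}
Let $X$ be a smooth $K$-special quasi-projective variety; for instance, let $d_X\equiv0$. Then the quasi-Albanese map of $X$ is $\pi_1$-exact, and every representation $\pi_1(X)\to\GL_N(\C)$ has virtually $2$-step nilpotent image. If $X$ is projective, the image is virtually abelian.
\end{thmx}

The bound $2$ is attained, as in \cite{CDY3}, by the complement of the zero section in a line bundle of nonzero degree on an elliptic curve. This surface is covered by $\C^2$, and its fundamental group is a Heisenberg group.

Here is the earlier work. Yamanoi \cite{Yam10} proved virtual abelianity of linear monodromy on projective manifolds with a Zariski dense entire curve. For special and $h$-special quasi-projective varieties, Cadorel, Deng and Yamanoi \cite{CDY3} proved virtual nilpotency, and Cao, Deng, Hacon and P\u aun \cite[Theorem B]{CDHP} bounded the class by $2$; see also \cite{OAI2}. The special case has since been settled for the whole fundamental group, in \cite{OAI1} for compact manifolds and by Jiang and Li \cite{JL} in general. Polevoy and Rogov \cite{PR} showed that nilpotency of $\pi_1(X)$ alone does not force class $2$.

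The results on special varieties do not apply here, because the implication from $K$-special, or even $h$-special, to special is a conjecture of Green--Griffiths--Lang type. The results on $h$-special varieties do not apply either, because $d_X\equiv0$ is not known to give an entire curve through a general point. Theorem \ref{B} contains the $h$-special case of \cite[Theorem B]{CDHP}, and it follows from the case of Theorem \ref{A} in which $S$ is a point.

We do not prove that $\pi_1(X)$ itself is virtually nilpotent in Theorem \ref{B}, and we do not treat coefficients of positive characteristic.

\subsection{Results on holomorphic discs}
The map $c$ is the largest fibration along which holomorphic discs satisfy a Schwarz lemma (\S\ref{hyp}). We must show that large monodromy on its fibers would allow us to enlarge it. The discs need not lie in the fibers, so we need estimates in families. The main one is the following.

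\begin{thmx}\label{C}
Let $A\to S$ be a semi-abelian scheme over a smooth variety, and let $\nu:Y\to A$ be a finite morphism from a normal variety dominating $S$. Let $\Delta\subset Y$ be a reduced divisor, possibly empty, and let $Z\supset\Sing Y$ be closed of codimension at least two. Assume that the geometric generic fiber of $Y\setminus(\Delta\cup Z)\to S$ is irreducible and of log general type.

Call a holomorphic map $f:\bD\to Y$ \emph{admissible} if $f^*\Delta$ has no simple zero outside $f^{-1}(Z)$. Then for every point $p$ of some dense Zariski open subset of $Y\setminus Z$, there are neighborhoods $V\subset Y$ of $p$ and $\bB\subset S$ of its image such that $|f'(0)|$ is bounded over all admissible $f:\bD\to Y|_{\bB}$ with $f(0)\in V$.
\end{thmx}

When $S$ is a point, $\nu$ is an embedding and $\Delta=\varnothing$, this is due to Yamanoi \cite{Yam23}. Our proof turns a sequence of discs into a point with values in a differential field. It then uses Ax's argument with invariant forms \cite{Ax}, and an auxiliary section modeled on the codimension two estimates of \cite{Yam04,NWY}.

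The second result treats the semisimple part of the monodromy.

\begin{thmx}\label{D}
Let $c:U\to S$ be the fibration constructed in Lemma \ref{red}. A representation of $\pi_1(U)$ whose Zariski closure has semisimple identity component has finite image on the fibers of $c$.
\end{thmx}

The use of spectral covers for such questions goes back to \cite{Zuo,Yam10}. We use spectral covers of Higgs bundles in place of harmonic maps to buildings. Local systems with nilpotent Higgs field are handled by the counting argument of Esnault and Groechenig \cite{EG}.

Theorems \ref{C} and \ref{D} are proved independently in \S\ref{bloch} and \S\ref{ss}. In \S\ref{end} we combine them with \cite[Theorem A]{CDHP} to prove Theorem \ref{A}.

\subsection{Proof of Theorem \ref{B}}
Let $c$ be as in Theorem \ref{A}. By (i), a null set lies either in one fiber of $c$ or in $X\setminus U$. These sets are Zariski closed, so the graph of $\sim$ lies in $(U\times_SU)\cup(X\setminus U)^2$. If $X$ is $K$-special, $S$ must therefore be a point. The only fiber is then dense and closed, so it equals $X$. Now apply (ii) and (iii). \qed

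\section*{Notations and conventions}
\begin{itemize}[leftmargin=*]
\item Varieties are irreducible and quasi-projective, and finite \'etale covers are connected. A $2$-step nilpotent group has class at most $2$.
\item $\bD$ is the unit disc, $k_X$ is the Kobayashi--Royden pseudometric, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.
\item A representation is \emph{big} if it has infinite image on the normalization of each positive-dimensional closed subvariety through a very general point.
\item The letter $C$ denotes a constant that may change from line to line.
\end{itemize}

\section{Technical preliminaries}

\subsection{The hyperbolic reduction}\label{hyp}
\begin{dfn}
A dominant rational map $g:X\dashrightarrow S$ from a smooth variety is \emph{hyperbolic} if some smooth dense Zariski open set $S^\circ\subset S$ has a continuous Hermitian metric such that $\|dg\|\le k_X$ over a dense Zariski open subset of $X$. We allow $S$ to be a point.
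\end{dfn}

By a partition of unity, it suffices to bound $|(g\circ f)'(0)|$ for discs $f$ centered in that open subset, locally uniformly in $g(f(0))\in S^\circ$. Precomposing a hyperbolic map with a dominant morphism gives a hyperbolic map.

\begin{lem}\label{red}
Let $X$ be a smooth variety.
\begin{enumerate}
\item There is a hyperbolic map, the \emph{hyperbolic reduction} of $X$, through which all others factor. Its general fiber is irreducible.
\item The dimension of its target is unchanged by finite \'etale covers and by proper birational morphisms of smooth varieties.
\item It is represented by a smooth morphism $c:U\to S$ onto a smooth variety which is a topological fiber bundle, has connected fibers closed in $X$, and satisfies Theorem \ref{A}(i). Moreover $c$ is the hyperbolic reduction of $U$, and this remains true after shrinking $S$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Hyperbolicity depends only on the subfield $g^*\C(S)\subset\C(X)$. It passes to a compositum of two subfields, by using the product map. It passes to a finite extension inside $\C(X)$, by pulling back the metric on the \'etale locus. Take a hyperbolic subfield of maximal transcendence degree that is algebraically closed in $\C(X)$.

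(ii) Discs centered in the isomorphism locus of a proper birational morphism lift, so the pseudometrics agree there. For \'etale covers it suffices to treat a Galois cover $X'\to X$. The group acts on a model of the target of the hyperbolic reduction of $X'$. Average the metric and pass to the quotient. Since $k_{X'}$ is the pullback of $k_X$, this gives a hyperbolic map on $X$ whose target has the same dimension.

(iii) Resolve the map by a sequence $\mu:X'\to X$ of blow-ups with smooth centers, obtaining a morphism $g$ to a compactification of $S^\circ$. The Kobayashi--Royden pseudometric is upper semicontinuous \cite{Roy}, so $\|dg\|\le k_{X'}$ on all of $g^{-1}(S^\circ)$. Thus $g$ contracts every rational curve meeting this set. The fibers of $\mu$ are rationally chain connected. Hence $g^{-1}(S^\circ)=\mu^{-1}(U)$ for an open set $U$, and $g$ descends to $c:U\to S^\circ$. Since $\mu$ is proper, preimages of compact sets under $c$ are closed in $X$. Semicontinuity gives $\|dc\|\le k_X$ on $U$. Shrink $S=S^\circ$ so that $c$ is smooth and a topological fiber bundle.

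Let $x\in U$, and suppose that the closed ball of radius $r$ about $c(x)$ is compact. Its preimage is closed in $X$. So a path through a chain of discs which starts at $x$ and has Poincar\'e length $t<r$ stays in $U$, and its image in $S$ has length at most $t$. This proves Theorem \ref{A}(i). It also gives $k_U\le(\lambda\circ c)k_X$ for a positive continuous function $\lambda$ on $S$. The hyperbolic reduction of $U$ dominates $S$, and dividing its metric by $\lambda$ makes it hyperbolic for $X$. It therefore equals $c$.
\end{proof}

\subsection{Results from the literature}\label{known}
A morphism $p:X\to A$ is \emph{$\pi_1$-exact} if it is dominant, its general fiber $F$ is connected, and $\pi_1(F)\to\pi_1(X)\to\pi_1(A)\to1$ is exact. In the next three statements $X$ is a smooth variety.

\begin{thm}[{\cite[Theorem A]{CDHP}}]\label{cdhp}
If the quasi-Albanese map of $X$ is $\pi_1$-exact, every representation of $\pi_1(X)$ with connected nilpotent Zariski closure has $2$-step nilpotent image.
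\end{thm}

\begin{thm}[{\cite[Proposition 2.5, Corollary B]{CDY2}}]\label{descent}
Let $\varrho:\pi_1(X)\to G(\C)$ be Zariski dense, with $G$ connected and semisimple. After a finite \'etale cover and a proper birational modification of $X$, it is the pullback of a big Zariski dense representation under a dominant morphism with connected general fibers to a smooth variety.
\end{thm}

\begin{thm}[\cite{Ara,ACM}]\label{arapura}
Let $\chi$ be a character of $\pi_1(X)$ of infinite order with $H^1(X,\C_\chi)\ne0$. Then $\chi$ is pulled back, by a surjective orbifold morphism to an orbifold curve, from a character with nonzero $H^1$.
\end{thm}

\begin{thm}[{\cite[Theorems 26, 27]{Kaw}}]\label{kawamata}
Let $Y$ be a normal variety that is finite over a semi-abelian variety. Either $Y$ is semi-abelian, or a finite \'etale cover of $Y$ maps onto a positive-dimensional normal variety of log general type that is finite over a semi-abelian variety.
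\end{thm}

\section{Bloch's principle over a semi-abelian scheme}\label{bloch}
In this section we prove Theorem \ref{C}. We may shrink $S$, make a finite \'etale base change, and add $\Sing\Delta$ to $Z$. So assume that $S$ is affine, that $A$ is an extension of an abelian scheme by a split torus $\bT$, and that all geometric endomorphisms of the generic abelian quotient are defined over $S$. Fix a countable algebraically closed field $k_0\subset\C$ over which all these data are defined, and put $W=\nu(Y)$.

A semi-abelian subvariety is determined by its toric part and its image in the abelian quotient. Hence every semi-abelian subvariety of $A$ over an extension of $k_0(S)$ is defined over $k_0(S)$.

\subsection{The universal vector extension}
Let $A^\natural\to A$ be the pullback of the universal vector extension of the abelian quotient. We use the following standard facts; see \cite[\S10.1]{Del} and \cite[Appendix]{BP}. The functor $A\mapsto A^\natural$ is exact. Over a ball $\bB\subset S$, with $\Lambda=H_1(A_s,\Z)$, the exponential map gives an analytic isomorphism
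\[
A^\natural|_{\bB}\simeq(\Lambda_\C/\Lambda)\times\bB .
\]
The kernel of $A_s^\natural\to A_s$ is the vector group $F^0_s\subset\Lambda_\C$. These trivializations define an algebraic connection on $A^\natural\to S$, compatible with the group law.

A smooth projective fan for $\bT$ gives an equivariant compactification $\ol A\to S$ and an affine bundle $\ol A{}^\natural\to\ol A$. Each stratum of $\ol A{}^\natural$ is a quotient of $A^\natural$ by a subtorus. The connection extends to $\ol A{}^\natural$ and is tangent to the strata.

Over a compact ball, $\exp(w)$ is the translate of a point in a fixed compact subset of $\ol A{}^\natural$ by a vector in $F^0_s$ of size $O(|w|)$. Indeed, for the abelian quotient, real homology is a real complement to $F^0_s$. Also, the image in $T_{\ol A}(-\log\partial A)$ of a horizontal vector field is affine along the fibers of $\ol A{}^\natural\to\ol A$, because the connection respects the group law.

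\subsection{A generic sequence of discs}
Suppose that the points at which Theorem \ref{C} fails are Zariski dense. Only countably many varieties, morphisms, charts and sections are defined over $k_0(S)$; list them. Choose a point $p_n$ of failure where $Y$ is smooth, $\nu$ is an immersion, and the first $n$ nonzero elements of $k_0(Y)$ are regular and nonzero. Let $V_n$ be a compact neighborhood of $p_n$ on which this persists. We also require the first $n$ listed objects to spread out over a closed ball $\bB_n$ about the image of $p_n$.

Take $\bB_n$ so small that one subspace $\Lambda'_n\subset\Lambda_\C$ is complementary to $F^0_s$ for all $s\in\bB_n$. For a disc $f$ over $\bB_n$ centered near $p_n$, put $h=\nu\circ f$ and let $s$ be its projection to $S$. Then $h$ lifts to
\[
\tilde h=\exp w:\bD\to A^\natural,\qquad w:\bD\to\Lambda_n',\qquad |w(0)|\le C_n .
\]
Here $C_n\ge n$ is one constant, independent of $f$, which serves for all the estimates below that involve only $V_n$, $\bB_n$, the periods, and the first $n$ listed objects. Any fixed object over $k_0$ is among these for large $n$. For example, in a Hermitian norm on $T_{\ol A}(-\log\partial A)$, the preceding subsection gives
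\begin{equation}\label{compare}
\|h'\|\le C_n|w'|+C_n(1+|w|)|s'|,\qquad
|w'|\le C_n\|h'\|+C_n^2(1+|w|)|s'|.
\end{equation}

Since the theorem fails at $p_n$, we can choose an admissible disc $f=f_n$ with
\[
|s'|\le C_n^{-3},\qquad \log|w'(0)|\ge C_n ,
\]
and with $|w'(0)|$ as large as we like. To get the first condition, take a disc over a very small ball and replace $f(z)$ by $f(z/2)$. From now on we omit the index $n$.

For large $n$ there is $r\in[\frac12,\frac34]$ such that, with $M=\max_{|z|\le r}|w'|$ and $\ell=\log M$,
\begin{equation}\label{borel}
|w'|\le M^2\quad\text{on }D:=\{|z|<r+1/\ell\}.
\end{equation}
Otherwise, starting at $\frac12$, we could replace $r$ by $r+1/\ell$ indefinitely. Each step at least doubles $\ell$, so the steps would sum to less than $\frac14$ while $M$ tends to infinity.

Put $D_0=\{|z|<M^{-3}\}$. On $D_0$ the functions $w$ and $s$ vary by at most $1/M$. Since $\nu$ is finite, we may assume that
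\begin{equation}\label{generic}
f(D_0)\subset V_n.
\end{equation}

\subsection{Fields of moderate functions}
Fix a free ultrafilter on the indices $n$. All assertions are meant for almost all $n$, and $C$ is independent of $n$. A sequence of numbers is \emph{moderate} if it is bounded by $\exp(\ell^C)$ for some $C$. It is \emph{negligible} if it is bounded by $\exp(-\ell^C)$ for every $C$. Moderate sequences modulo negligible ones form an algebraically closed field $\kk$.

A function that is moderate, negligible or non-negligible along every sequence of points is so uniformly, as one sees by choosing nearly extremal points. We use this principle without further comment.

Let $D'$ be a sequence of discs of non-negligible radius at most $1$. Let $D'^{(j)}$ be the concentric closed disc shrunk by the factor $1-\ell^{-j}$. Let $\cO(D')$ be the ring of sequences of holomorphic functions that are moderate on every $D'^{(j)}$. An element is negligible if it is so on every $D'^{(j)}$. Differentiation preserves both notions.

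\begin{lem}\label{factor}
If $u\in\cO(D')$ is not negligible, then on each $D'^{(j)}$ we have $u=pe^g$, where $p$ is monic of degree at most $\ell^C$ with zeros in $D'$, and $|g|\le\ell^C$. In particular, $u$ is non-negligible at non-negligible distance from its zeros, and $\int_{D'^{(j)}}|u'/u|\le\ell^C$.
\end{lem}

\begin{proof}
Increase $j$ so that $\log|u|\ge-\ell^C$ at a point of $D'^{(j)}$. We have $\log|u|\le\ell^C$ on $D'^{(j+2)}$, and the Green function of this disc is at least $\ell^{-C}$ on $D'^{(j+1)}\times D'^{(j+1)}$. By the Poisson--Jensen formula, $u$ has at most $\ell^C$ zeros in $D'^{(j+1)}$. Let $p$ have these zeros. The maximum principle gives $\log|u/p|\le\ell^C$. The inequalities of Harnack and Borel--Carath\'eodory then bound a branch of $\log(u/p)$ on $D'^{(j)}$.
\end{proof}

It follows that $\cO(D')$ modulo negligible elements is a domain. Let $K(D')$ be its fraction field. Restriction to a subdisc of non-negligible radius is injective. The field of constants of $K(D')$ is $\kk$, as one sees on a subdisc where the denominator has moderate inverse. Put $\K=K(D)$. It contains $k_0(S)$ and the periods, evaluated along $s$, and the components of $w$.

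A \emph{small disc} is a disc of non-negligible radius contained in some $D^{(j)}$. A map from a small disc $D'$ to a $k_0$-variety is \emph{moderate} if it takes values in one affine chart, with coordinates in $\cO(D')$. It then defines a $K(D')$-point. By \eqref{generic}, $\tilde h$ is moderate on $D_0$ and defines a point $x_0\in A^\natural(K(D_0))$ which lies over the generic point of the $k_0$-variety $W$.

Let $\delta$ be the derivation on $\ol A{}^\natural_\K$ extending $d/dz$ that is the sum of the horizontal lift and the invariant vector field $w'$. Then
\[
(a\circ\tilde h)'=(\delta a)\circ\tilde h
\]
for local functions $a$ with coefficients in $\K$. Each point $\tilde h(z)$ has moderate coordinates in one of finitely many affine charts of $\ol A{}^\natural$. These coordinates solve a polynomial differential equation with moderate coefficients. So, for a given fan, there is a non-negligible $r_0\le M^{-3}$ such that $\tilde h$ is moderate on every small disc $D'$ of radius at most $r_0$. We write $x_{D'}\in\ol A{}^\natural(K(D'))$ for the resulting point. It may lie in a boundary stratum.

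\subsection{The Zariski closure of the discs}
\begin{prop}\label{coset}
Suppose that $\tilde h$ is moderate as a map to $A^\natural$ on a small disc $D'$. Let $Q\subset A^\natural_\K$ be the Zariski closure of the resulting point.
\begin{enumerate}
\item There is a semi-abelian subvariety $B$ such that $Q$ is invariant under $B^\natural$ and has finite image in $(A/B)_\K$.
\item Every small disc $D''$ contains a small disc on which $\tilde h\bmod B^\natural$ is moderate and defines a point of $Q/B^\natural$.
\end{enumerate}
The same holds with $A$ replaced by its quotient by a subtorus.
\end{prop}

\begin{proof}
(i) The ideal of $Q$ is stable under $\delta$. The function field $L=\K(Q)$ is a differential subfield of $K(D')$, so its constants are $\kk$. Let $\omega_1,\dots,\omega_b$ be the invariant forms dual to a basis of $\Lambda$. They are defined over $\K$, since $\K$ contains the periods, and their Lie derivatives along $\delta$ vanish. Hence the kernel of the surjection
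\[
L^b\to\Omega_{L/\K},\qquad (a_i)\mapsto\textstyle\sum a_i\omega_i,
\]
is stable under differentiation of the coordinates. Its reduced echelon basis therefore has constant entries. Its annihilator is spanned by a subspace $\kt\subset\Lambda\otimes\kk$ of dimension $\dim Q$, and the invariant vector fields in $\kt$ are tangent to $Q$. Thus the connected stabilizer $T$ of $Q$ has Lie algebra $\kt\otimes\K$, and $Q$ is geometrically a finite union of $T$-cosets.

Let $B$ be the image of $T$ in $A_\K$. The kernels of $T\to B$ and $A^\natural\to A$ are vector groups, so $T$ contains the torsion subgroup of $B^\natural$. That subgroup is Zariski dense in $B^\natural$, as the analytic description shows. Hence $B^\natural\subset T$.

(ii) Divide by $B^\natural$ and keep the notation. Now $T$ is a vector subgroup of $F^0$. Choose a closed point $y\in Q$. Over $\ol\K$, the set $Q$ is the union of the $T$-cosets through the conjugates of $y$. Choose a non-negligible $u\in\cO(D)$ such that these objects and this description are defined after inverting $u$. They can then be specialized to $\kk$ wherever $u$ is not negligible.

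By Lemma \ref{factor}, a suitable small translate of the segment between the centers of $D'$ and $D''$ stays at non-negligible distance from the zeros of $u$. Call it $[z',z'']$. On a convex neighborhood of non-negligible width, the conjugates of $y$ are represented by holomorphic sections $y_i$ of $A^\natural$ with moderate coordinates. To see this, include in $u$ the discriminant of a primitive element of $\K(y)$ and the norm of a Jacobian minor expressing the smoothness of $A^\natural/S$ at $y$. The roots of the minimal polynomial give points satisfying the equations of $A^\natural$ up to negligible errors, and Newton's method removes the errors.

For some $i$, the point $\tilde h(z')-y_i(z')$ reduces to a point of $T$. So a branch of $v=w-\log y_i$ is moderate at $z'$, with reduction in $\kt$. Since $Q$ is stable under $\delta$, the vector $w'-(\log y_i)'$ is tangent to $Q$ at $y_i$. That is, $v'$ is moderate with reduction in the constant subspace $\kt$. By integration the same holds for $v$ on the whole neighborhood. Thus $\tilde h=y_i+\exp v$ is moderate near $z''$ and reduces to a point of $Q$.

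The proof uses nothing about $Y$, so it applies to quotients of $A$ as well.
\end{proof}

From now on $Q$ and $B$ are those attached to $x_0$.

\subsection{A zero estimate}
The image of $Q$ in $A_\K$ lies in $W_\K$ and is invariant under $B$. The set $\{a: a+B\subset W\}$ is closed, is defined over $k_0(S)$, and contains the image of $x_0$. Hence $B$ stabilizes $W$.

Let $P$ and $Y_P$ be the generic fibers of $W$ and $Y$ over $W/B$. Then $P$ is a $B$-torsor. Let $R_P\subset Y_P$ be the union of $\Delta\cap Y_P$ and the ramification divisor of $Y_P\to P$. Choose the fan so that it contains a complete fan for the toric part of $B$. Refine it so that the closure of $\nu(R_P)$ in $\ol P$ contains no $B$-orbit; see \cite[\S3]{NWY}.

The strata belonging to that subfan form an open subset of $\ol A$ which is proper over $A/B$, and $\ol P$ is one of its fibers. Let $\ol Q$ be the closure of $Q$ in $\ol A{}^\natural_\K$. It is the preimage of $Q/B^\natural$ over this open subset. Each of its geometric components is an affine bundle over a base change of $\ol P$. Proposition \ref{coset}(ii) gives
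\begin{equation}\label{inQ}
x_{D'}\in\ol Q\quad\text{for every small disc $D'$ of radius at most $r_0$.}
\end{equation}

Fix an ample bundle $\cO(1)$ on $\ol A$ whose pullback gives a locally closed embedding of $\ol A{}^\natural$ in a projective space over $S$. Let $\ol Y$ be the normalization of $\ol W$ in $k_0(Y)$. By easy addition, $Y_P\setminus(\Delta\cup Z)$ is of log general type. The log canonical bundle of $\ol P$ is trivial, and $\ol Y_P\to\ol P$ is log \'etale at the generic points of the boundary. So the big log canonical divisor of a resolution pushes forward to a divisor supported on $\ol R_P$. By Kodaira's lemma, $\nu^*\cO(-1)$ has a nonzero rational section $e$ that is regular on $\ol Y_P\setminus\ol R_P$.

Let $R\subset\ol Y$ be the polar locus of $e$. On each affine chart, let $\theta_a$ be finitely many generators of the ideal of $\nu(R)$. For some $m\ge1$, all the $\theta_a^me$ are regular, hence integral over the coordinate ring of the chart. Therefore
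\begin{equation}\label{ebound}
\theta_a^me\ \text{ is moderate along $f$ wherever $h$ is moderate in the chart.}
\end{equation}

\begin{lem}\label{zero}
No point $x_{D'}$ lies over $\nu(R)$. Moreover, there are an integer $\kappa\ge1$ and a non-negligible $u\in\cO(D)$ with the following property. If $z\in D^{(j)}$ is at non-negligible distance from the zeros of $u$, then one of the numbers $(\theta_a\circ h)^{(i)}(z)$ with $i\le\kappa$ is not negligible.
\end{lem}

\begin{proof}
Suppose that $x_{D'}$ lies over $\nu(R)$. By \eqref{inQ} it lies in a stratum $A^\natural/\bT'$ with $\bT'\subset B$. The quotient map $A^\natural\to A^\natural/\bT'$ extends to a retraction of a Zariski neighborhood of this stratum onto it. So on a subdisc, $\tilde h\bmod\bT'$ is moderate and defines the point $x_{D'}$.

Apply Proposition \ref{coset} to $A/\bT'$, with $D''=D_0$. It shows that $x_0\bmod\bT'$ is in the Zariski closure of $x_{D'}$, and so lies over $\nu(R)$. Since $x_0$ is generic, the subvariety $W/\bT'$ of the stratum is contained in $\nu(R)$. Then the closure of $\nu(R_P)$ contains a $B$-orbit, contrary to the choice of the fan.

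Choose $\kappa$ so that, on each chart over $\K$, the $\delta^i\theta_a$ with $i\le\kappa$ generate an ideal stable under $\delta$. Let $u$ be a common denominator for the resulting identities. Near $z$, the vector of derivatives $(\theta_a\circ h)^{(i)}$ solves a linear system with moderate coefficients and a negligible forcing term. If it were negligible at $z$, Gronwall's lemma would make it negligible on a small disc. This contradicts the first assertion.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Choose finitely many rational functions $g_j$ on $\ol A$, defined over $k_0$ and invertible at the generic point of $W$, such that near every point some of the $d\log g_j$ form a basis of $\Omega_{\ol A}(\log\partial A)$. Local equations of the boundary, together with the other local coordinates shifted by constants, will do. Then
\begin{equation}\label{dlog}
\|h'\|\le C_n\sum_j\left|\frac{(g_j\circ h)'}{g_j\circ h}\right| .
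\end{equation}
Write $g_j=H_{2j}/H_{2j+1}$, where the $H_i$ are sections of one bundle $\cO(d_0)$ that do not vanish identically on $W$.

\medskip\noindent\emph{Step 1: we construct an auxiliary section.}
Let $Z'\subset\ol A$ be the closure of the images of $Z$ and of the components of $R$ that do not meet $\ol Y_P$. Suppose that $f(z)\in R$ and $h(z)\notin Z'$. Then every $\theta_a\circ h$ vanishes to order at least two at $z$. On $\Delta$ this follows from admissibility. Along a ramification divisor, $\theta_a\circ\nu$ itself vanishes to order at least two.

Let $\Xi\subset\ol Q$ consist of the points that lie over $Z'$ or satisfy $\theta_a=\delta\theta_a=0$ for all $a$, and at which some $\delta^i\theta_a$ with $i\le\kappa$ is nonzero. The set $\Xi$ has codimension at least two. Indeed, $Z'$ meets $\ol P$ in codimension at least two, and the $\theta_a$ cut out a reduced divisor on $\ol Q$. If all $\delta\theta_a$ vanish on a component of this divisor, then its ideal is stable under $\delta$, so it does not meet $\Xi$.

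For $d\gg0$ put $k=m\kappa(d+d_0)$. We claim that there is a form $\sigma$ of degree $d$ over $\K$, not identically zero on $Q$, such that in local trivializations
\begin{equation}\label{aux}
\delta^i\sigma|_\Xi=0\qquad(0\le i<k).
\end{equation}
This is clear if $\Xi$ is empty. Otherwise, choose affine coordinates around the generic points of $\Xi$, and multiply $\delta$ by a polynomial that is nonzero at these points and clears its denominators. This does not change the conditions \eqref{aux}, and the new derivation raises degrees by a bounded amount. So \eqref{aux} imposes
\[
O\bigl(k(d+k)^{\dim Q-2}\bigr)=O(d^{\dim Q-1})
\]
linear conditions. The space of forms of degree $d$ on $Q$ has dimension of order $d^{\dim Q}$, which proves the claim.

Take the coefficients of $\sigma$ in $\cO(D)$, and consider the meromorphic functions
\[
G_i=\sigma(\tilde h)\,e(f)^{d+d_0}\,H_i(h).
\]
We have $G_{2j}/G_{2j+1}=g_j\circ h$. On $D_0$ the $G_i$ are holomorphic and not negligible, by \eqref{generic} and because $x_0$ is dense in $Q$.

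\medskip\noindent\emph{Step 2: we bound $G_i$ near its poles.}
The poles in $D^{(4)}$ lie in $\cP=f^{-1}(R)\cap D^{(4)}$. By Lemma \ref{zero}, on each small disc of radius $r_0$ some $\theta_a\circ h$ is not negligible. By Lemma \ref{factor} and \eqref{ebound}, the concentric disc of half the radius contains at most $\ell^C$ points of $\cP$, and at most $\ell^C$ poles of $G_i$ counted with multiplicity. In particular $\#\cP$ is moderate.

Cover $D^{(4)}$ by moderately many such discs, and choose a circle $\Gamma$ between $\partial D^{(3)}$ and $\partial D^{(4)}$ at non-negligible distance from the zeros of the corresponding $\theta_a\circ h$. The $G_i$ are moderate on $\Gamma$.

Express \eqref{aux} by Nullstellensatz identities, and include their denominators in the function $u$ of Lemma \ref{zero}. Call the discs of radius $r_0/4$ about the zeros of $u$ in $D^{(5)}$ the \emph{holes}. There are at most $\ell^C$ holes. Let $z\in\cP$ lie outside them. By \eqref{inQ}, Lemma \ref{zero} and Step 1, the derivatives of $\sigma(\tilde h)$ of order less than $k$ are negligible at $z$. Choose a negligible $\tau>0$ such that all of them are at most $\tau^k$, for all such $z$.

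Let $\cN$ be the $\tau$-neighborhood of $\cP$. Its components have negligible diameter and negligible total perimeter. Let $z$ be on the boundary of a component which lies inside $\Gamma$ and meets no hole. Taylor's formula gives
\[
|\sigma(\tilde h)(z)|\le\exp(\ell^C)\,\tau^k .
\]
For some $a$, the Taylor polynomial of degree $\kappa$ of $\theta_a\circ h$ at $z$ has a non-negligible coefficient. This polynomial therefore has modulus at least $\exp(-\ell^C)\tau^\kappa$ on some circle about $z$ of radius between $\tau/4$ and $\tau/2$. As $\tau$ is negligible, the same holds for $\theta_a\circ h$. The function $e(f)$ has no pole within this circle. By \eqref{ebound} and the maximum principle,
\[
|e(f)(z)|\le\exp(\ell^C)\,\tau^{-m\kappa}.
\]
By the choice of $k$, the numbers $G_i(z)$ are moderate.

\medskip\noindent\emph{Step 3: we remove the poles.}
There is a monic polynomial $\Pi$ of degree at most $\ell^C$, with zeros in $D$, such that no $\Pi G_i$ has a pole in a component of $\cN$ that meets a hole. Inside $\Gamma$ define the moderate holomorphic functions
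\[
u_i(z)=\frac1{2\pi\sqrt{-1}}\int_\Gamma\frac{\Pi(\zeta)G_i(\zeta)}{\zeta-z}\,d\zeta .
\]
The difference $\Pi G_i-u_i$ is a Cauchy integral over the boundaries of the remaining components of $\cN$. By Step 2, this difference and its derivative are negligible at non-negligible distance from $\cP$. Restricting to $D_0$, we see that $u_i$ is not negligible.

\medskip\noindent\emph{Step 4: completion of the proof.}
Remove from $D^{(2)}$ discs of non-negligible radius and total area at most $M^{-3}$ about $\cP$ and the zeros of the $u_i$. On what remains,
\[
\frac{(g_j\circ h)'}{g_j\circ h}=\frac{u_{2j}'}{u_{2j}}-\frac{u_{2j+1}'}{u_{2j+1}}+\text{negligible}.
\]
Everywhere we have $\|h'\|\le M^3$, by \eqref{compare} and \eqref{borel}. Thus \eqref{dlog} and Lemma \ref{factor} give $\int_{D^{(2)}}\|h'\|\le\ell^C$.

By \eqref{compare}, $|w'|\le\ell\|h'\|+\frac12(1+|w|)$. The circular means of $|w'|$ increase with the radius, so $\int|w-w(0)|\le\int|w'|$ on $D^{(2)}$. It follows that $\int_{D^{(2)}}|w'|\le\ell^C$. The mean value inequality at a point with $|z|\le r$ and $|w'(z)|=M$ now gives $e^\ell=M\le\ell^C$. This is impossible, since $\ell\to\infty$. \qed

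\section{Semisimple local systems}\label{ss}

\subsection{A potential with a logarithmic pole}
\begin{lem}\label{bump}
Let $(\Sigma,\omega)$ be a projective manifold with a K\"ahler form. Let $\eta\ne0$ be a holomorphic $1$-form whose pullback to a prime divisor $E=\{s_E=0\}$ vanishes. For every $\ep>0$ there are a constant $C$ and a function $\chi\le0$ such that $e^\chi$ is continuous and is positive off a proper subvariety, and
\[
\chi\le\log\|s_E\|^2+C,\qquad dd^c\chi\ge-\ep\omega-C\tfrac{i}{2\pi}\eta\wedge\bar\eta .
\]
\end{lem}

\begin{proof}
Let $A=\C^g/\Lambda$ be the quotient of the Albanese variety by the largest abelian subvariety on which $\eta$ vanishes. The image of $E$ in $A$ is a point, which we take as the origin. We construct $\chi$ on $A$, with $\omega$ flat, and pull it back.

Let $G=H/(H\cap\Lambda)$ be the immersed subgroup defined by a complex subspace $H\subset\C^g$, with its Lie group topology. A \emph{bump} on $G$ is a compactly supported function $\chi\le0$ such that $e^\chi$ is continuous, vanishes only at $0$, and is $O(|x|^2)$ there. On $G=0$ we take $\chi=-\infty$.

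First let $H_1\subset H$, and let $\chi_1$ be a bump on the corresponding group $G_1$ with $dd^c\chi_1\ge-\ep\omega$. Let $H_1^\perp$ be the orthogonal complement in $H$. The local isometry $G_1\times H_1^\perp\to G$ is injective near the product of the support of $\chi_1$ with a small ball. Take a quasi-plurisubharmonic bump $\chi_2$ supported in that ball. Then $\max(\chi_1,\chi_2)$, extended by zero, is a bump $\chi$ on $G$ with
\begin{equation}\label{thick}
dd^c\chi\ge-\ep\omega-C\,dd^c|\mathrm{pr}_{H_1^\perp}|^2 .
\end{equation}

We now show by induction on $\dim H$ that if $H\subset\ker\eta$, then $G$ has a bump with $dd^c\chi\ge-\ep\omega$ for every $\ep>0$. Suppose $H\neq0$. Then $G$ is not compact, so the real span $K$ of $H\cap\Lambda$ is a proper subspace of $H$. Put $H_1=K\cap iK$. The map $x:G\to H/K$ is proper, and $dd^c|x|^2$ is a constant semipositive form with kernel $H_1$. By induction and \eqref{thick}, $G$ has a bump with $dd^c\chi\ge-\ep\omega-C\,dd^c|x|^2$.

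Choose a smooth compactly supported radial function $q\le0$ on $H/K$ whose Hessian is at least $2C$ near $x(\operatorname{supp}\chi)$ and at least $-\ep$ everywhere. For this, let its radial derivative grow linearly at first and then decrease slowly to zero. Then $\chi+q\circ x$ is a bump whose $dd^c$ is at least $-O(\ep)\omega$. This completes the induction.

Finally, apply \eqref{thick} with $H_1=\ker\eta$ and $G=A$.
\end{proof}

\subsection{Higgs fields that are not nilpotent}
Let $Y=\ol Y\setminus D$, with $\ol Y$ smooth and projective and $D$ a simple normal crossing divisor. We use the following results of Mochizuki \cite{Moc02,Moc07}. A semisimple local system on $Y$ underlies a tame pure imaginary harmonic bundle $(V,\theta,h)$. The metric is unique up to flat automorphisms, and the construction is compatible with pullbacks and tensor operations. Suppose that the monodromy at infinity is unipotent. Then $(V,\theta)$ extends to a logarithmic Higgs bundle $\ol V$ with nilpotent residues and trivial parabolic structure. In local frames of $\ol V$, both $h$ and $h^{-1}$ are bounded by powers of $-\log\|s_D\|$.

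\begin{prop}\label{higgs}
Let $G$ be a simple adjoint group. Let $\tau:\pi_1(Y)\to G(\C)$ be big and Zariski dense, with unipotent monodromy at infinity. If the Higgs field of $\operatorname{Ad}\tau$ is not nilpotent, then the identity map of $Y$ is hyperbolic.
\end{prop}

\begin{proof}
\emph{Step 1: we define a divisor on the spectral cover.}
Choose a generically finite surjection $\pi:\Sigma\to\ol Y$ from a projective manifold such that the distinct eigenvalues of $\theta$ become sections $\eta_1,\dots,\eta_m$ of $\pi^*\Omega_{\ol Y}(\log D)$. After blowing up, $\pi^{-1}(D)$ has normal crossings and the generalized eigenspaces extend to subbundles $V_i\subset\pi^*\ol V$. As $\theta$ has trace zero, $m\ge2$. The residues are nilpotent, so the $\eta_i$ define holomorphic $1$-forms on $\Sigma$.

Let $E$ be the zero divisor of the map $\bigotimes\det V_i\to\det\pi^*\ol V=\cO_\Sigma$. At points where the $\eta_i$ are distinct, the sum of the $V_i$ is direct. So along each component of $E$, some $\eta_i-\eta_j$ with $i\ne j$ vanishes as a section of $\pi^*\Omega_{\ol Y}(\log D)$. In particular this form pulls back to zero on the component.

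Over $\Sigma^\circ=\pi^{-1}(Y)$, the metric $h$ induces a metric on $\cO(E)$. Let $p_i$ be the orthogonal projection onto $V_i$. By the Chern--Weil formula for Higgs subbundles, the curvature $\Theta$ is given, up to a positive factor, by
\begin{equation}\label{curv}
\Theta(\xi,\bar\xi)=\sum_i\Bigl(|(1-p_i)\partial_\xi p_i|^2+|(1-p_i)\theta(\xi)^*p_i|^2\Bigr).
\end{equation}

We claim that all the $\eta_i-\eta_j$ vanish on $\ker\Theta$ outside a proper real analytic subset. Work where $\pi$ is \'etale and the $\eta_i$ are distinct. Let $\xi\in\ker\Theta$, and suppose that the $\eta_i(\xi)$ are not all equal. Let $V_I$ be one generalized eigenspace of $\theta(\xi)$, and let $V_J$ be the sum of the others. Both are sums of some $V_i$. By \eqref{curv}, $V_I^\perp$ is a $\theta(\xi)$-invariant complement to $V_I$, so $V_I^\perp=V_J$.

For each partition $(I,J)$, this is a real analytic condition on the point. If it held identically, $V_I\oplus V_J$ would be an orthogonal decomposition of Higgs bundles, hence a flat decomposition. But $\operatorname{Ad}\tau$ is irreducible on every subgroup of finite index. This proves the claim.

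\medskip\noindent\emph{Step 2: we prove that $E$ is big.}
Let $n=\dim Y$, and let $\omega$ be a K\"ahler form with rational class. The potential of $\Theta$ relative to a smooth metric is $O(\log(-\log\|s_D\|))$. So $\Theta$ extends to a positive current with zero Lelong numbers, and $E$ is nef. Potentials with this growth have full Monge--Amp\`ere mass in any K\"ahler class \cite{GZ}. Hence
\[
\int_{\Sigma^\circ}(\Theta+\ep\omega+\gamma)^n=(E+\ep\omega+\gamma)^n
\]
for all $\ep>0$ and all smooth closed semipositive $\gamma$.

Suppose that the maximal rank $k$ of $\Theta$ is less than $n$. Comparing coefficients, we get for every holomorphic $1$-form $\alpha$
\[
\{i\alpha\wedge\bar\alpha\}\cdot E^k\cdot\{\omega\}^{n-k-1}
=\int_{\Sigma^\circ}i\alpha\wedge\bar\alpha\wedge\Theta^k\wedge\omega^{n-k-1}.
\]
This Hermitian form is semipositive. Its null space consists of the forms vanishing on $\ker\Theta$ at the points of rank $k$, so it contains all the $\eta_i-\eta_j$. The left side shows that the null space is the $(1,0)$-part of the radical of a \emph{rational} alternating form on $H^1(\Sigma,\Q)$. It therefore equals $a^*H^0(A,\Omega_A)$ for a morphism $a:\Sigma\to A$ to an abelian variety. The rank of $a$ is at most $k<n$.

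No component of $E$ dominates $a(\Sigma)$, because a nonzero form coming from $A$ pulls back to zero on it. So a component $\Phi$ of a general fiber of $a$ misses $E$ and has positive dimension. The function $-\log\|s_E\|_h$ extends to a plurisubharmonic function on $\Phi$, and is thus constant. By \eqref{curv}, $V_1$ is a flat subbundle along $\Phi\cap\Sigma^\circ$. The Zariski closure of the monodromy of $\Phi\cap\Sigma^\circ$ is therefore a normal subgroup of $G$ that acts reducibly. It is trivial, which contradicts the bigness of $\tau$. Hence $k=n$, $E^n>0$, and $E$ is big.

\medskip\noindent\emph{Step 3: we apply the Ahlfors--Schwarz lemma.}
Write $E=\sum m_bE_b$. Let $s_b$ be the canonical section of $\cO(E_b)$, and let $\gamma_b$ be the curvature of a smooth metric on it. Let $\alpha_b$ be a difference $\eta_i-\eta_j\neq0$ that vanishes along $E_b$. Let $\omega_0$ be a Fubini--Study form on $\ol Y$, and assume that $\omega\ge\pi^*\omega_0$.

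By Step 2 there are $\lambda>0$ and a function $\psi\le0$ with algebraic singularities such that $\sum m_b\gamma_b+dd^c\psi\ge2\lambda\omega$. Apply Lemma \ref{bump} to each $(E_b,\alpha_b)$ with $\ep=\lambda/\sum m_b$. This gives functions $\chi_b$ and a common constant $C_1$. Let $Y^\circ\subset Y$ be a dense Zariski open set over which $\pi$ is \'etale and $\psi$ and the $\chi_b$ are finite.

Let $f:\bD\to Y$ be nonconstant with $f(0)\in Y^\circ$. Normalize the components of $\bD\times_{\ol Y}\Sigma$ that dominate $\bD$, and let $g$ be the map from this finite cover of $\bD$ to $\Sigma$. On the cover, $\alpha_b(f')$ is a holomorphic function bounded by $C\|s_b\|\,|f'|_{\log}$. Here $|\cdot|_{\log}$ is a norm on $T_{\ol Y}(-\log D)$. Put
\[
v_b=\max\bigl(2+\log(C_1|\alpha_b(f')|^2),\ \chi_b\circ g+|z|^2\bigr)-\log\|s_b\circ g\|^2 .
\]
Where $C_1|\alpha_b(f')|^2<1$, the second entry has $dd^c\ge-\ep g^*\omega$. Where $C_1|\alpha_b(f')|^2>1/e$, the first entry is the larger one. Also $v_b\le C+\log(1+|f'|_{\log}^2)$, so the singularities over $E_b$ are removable. Thus $dd^cv_b\ge g^*(\gamma_b-\ep\omega)$.

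Sum $\lambda^{-1}(\psi\circ g+\sum m_bv_b)$ over the sheets. We obtain a function $v$ on $\bD$ with
\[
dd^cv\ge f^*\omega_0,\qquad v\le C+C\log(1+|f'|^2_{\log}),
\]
and $v(0)$ is bounded below locally uniformly in $f(0)\in Y^\circ$.

Let $\omega_P=\omega_0+dd^c\varphi$ be a metric of Poincar\'e type, where $\varphi\le0$ is a small multiple of $-\sum\log(-\log\|s_{D_i}\|^2)$. Then $|f'|_{\log}\le C|f'|_P\,|\log\|s_D\||$. For a small $t>0$ independent of $f$, the function
\[
\tilde v=v+\tfrac12\varphi\circ f+t\log\|s_D\circ f\|^2+t\log|f'|^2_{\omega_0}
\]
satisfies $dd^c\tilde v\ge\frac12f^*\omega_P$ and $\tilde v\le C+C\log(1+|f'|_P^2)$. Hence $u=(\tilde v+C'|z|^2)/C$ satisfies $\Delta u\ge e^u/C''$, with constants independent of $f$. The Ahlfors--Schwarz lemma bounds $u(0)$ from above. This bounds $|f'(0)|$ locally uniformly in $f(0)\in Y^\circ$.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
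Let $N$ be the image in $\pi_1(U)$ of the fundamental group of a fiber $F$. It is a finitely generated normal subgroup. By Lemma \ref{red}, we may replace $U$ by a finite \'etale cover and $c$ by the Stein factorization.

Call a representation of rank $r$ \emph{strongly irreducible} if it is irreducible on every subgroup of finite index in $N$. This can be tested on a single subgroup $N_r$ of finite index. Indeed, by Clifford theory, an irreducible representation of $N$ that fails the condition is either induced, or is projectively a tensor product with a factor of rank at least two and finite image. By Jordan's theorem it is then reducible on a subgroup whose index is bounded in terms of $r$. In particular, strong irreducibility is a Zariski open condition.

Suppose that Theorem \ref{D} fails. After a finite \'etale cover, the adjoint representation of a simple factor is a strongly irreducible representation in $\SL_r(\C)$ with $r\ge2$. Representations that are quasi-unipotent at infinity are Zariski dense in $\operatorname{Hom}(\pi_1(U),\SL_r)$ by \cite[Theorem 1.3]{EK}. Finitely generated subgroups of $\GL_r(\C)$ are virtually neat \cite[Theorem 6.11]{Rag}, and quasi-unipotent elements of neat groups are unipotent. So after another cover, the following set is nonempty:
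\[
\cS=\{\varrho:\pi_1(U)\to\SL_r(\C)\text{ strongly irreducible and unipotent at infinity}\}/\simeq .
\]

\medskip\noindent\emph{Step 1: every $\varrho\in\cS$ has nilpotent Higgs field.}
We check this on a cover where the Zariski closure $G$ is connected and the image is neat. Then $G$ is semisimple. The identity component of the closure of $\varrho(N)$ is normal in $G$ and acts irreducibly, so it equals $G$.

The Higgs field kills all flat tensors, so it takes values in the flat bundle with fiber $\operatorname{Lie}G$. If it is not nilpotent, then neither is the Higgs field of $\operatorname{Ad}\varrho_1$, for the projection $\varrho_1$ to some simple adjoint factor.

By Theorem \ref{descent}, after a cover and a modification $U'$ of $U$, the representation $\varrho_1$ comes from a big representation $\tau$ under a map $U'\to Y$. A general curve in $Y$ transverse to the boundary is dominated by a curve in $U'$. So the local monodromies of $\tau$ are quasi-unipotent, and hence unipotent by neatness. By Proposition \ref{higgs}, the map $U'\to Y$ is hyperbolic. By Lemma \ref{red}, it contracts the components of the general fibers over $S$. Then $\varrho_1(N)$ is finite, a contradiction.

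\medskip\noindent\emph{Step 2: $\cS$ is finite and consists of complex variations of Hodge structure.}
On a disc, a nilpotent Higgs field of rank $r$ satisfies $\Delta\log|\theta|^2\ge|\theta|^2/C$, with $C$ depending only on $r$. By the Ahlfors--Schwarz lemma it is uniformly bounded; compare \cite[Lemma 2.7]{Sim}. The flat connection is $\nabla_h+\theta+\theta^*$, with $\nabla_h$ unitary. So the trace of any fixed loop is bounded on $\cS$. A bounded constructible subset of the affine character variety is finite.

For $|t|=1$, the flat connections $\nabla_h+t\theta+\bar t\theta^*$ vary continuously and have trivial determinant. They are unipotent at infinity, since the residues stay nilpotent and the parabolic structure stays trivial. For $t$ near $1$ they lie in $\cS$, and so are isomorphic to $\varrho$. Uniqueness of the metric gives $(V,\theta,h)\simeq(V,t\theta,h)$. By the argument of \cite[Lemma 4.1]{Sim}, $\varrho$ underlies a polarized complex variation of Hodge structure.

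\medskip\noindent\emph{Step 3: the members of $\cS$ are integral.}
We follow \cite[\S3]{EG}, with the finiteness of $\cS$ in place of cohomological rigidity. The set $\cS$ is stable under $\operatorname{Aut}(\C)$, so its members are defined over a number field. Let $F'\to F$ be the cover given by $N_r$. Spread out $F'\to U$ together with good compactifications, and reduce to a finite field of large characteristic $p$.

For a prime $l\ne p$, consider the tame lisse $\ol\Q_l$-sheaves of rank $r$ on the geometric reduction of $U$ which have trivial determinant, are unipotent at infinity, and are irreducible on the reduction of $F'$. Let $\cS_l$ be the set of their isomorphism classes. Given any isomorphism $\ol\Q_l\simeq\C$, tame specialization embeds $\cS_l$ in $\cS$, and its members are $l$-adically bounded.

Fix a prime $l'$. Choose $l$ so large that all members of $\cS$ are integral at $l$. Then choose $p\neq l,l'$ prime to the orders of their residual images. These representations factor through the prime-to-$p$ fundamental group, so $\cS_l=\cS$.

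Frobenius permutes this finite set. Over a finite extension of the ground field, each member therefore descends, after a twist, to a lisse sheaf with trivial determinant. Drinfeld's theorem \cite[Theorem 1.1]{Dri} gives $l'$-adic companions, that is, lisse sheaves with the corresponding Frobenius polynomials. These are again tame and unipotent at infinity \cite[\S3]{EG}. Passing to companions preserves irreducibility and isomorphism over every finite extension of the ground field. So the companions are geometrically irreducible on $F'$, and geometrically pairwise distinct. Hence $\#\cS_{l'}\ge\#\cS$, and $\cS_{l'}=\cS$. As $l'$ was arbitrary, all members of $\cS$ are integral.

\medskip\noindent\emph{Step 4: completion of the proof.}
Let $\varrho\in\cS$. It is integral, and all its Galois conjugates underlie polarized complex variations of Hodge structure. As in the proof of \cite[Theorem 5]{Sim}, it is a direct summand of a polarized $\Z$-variation of Hodge structure. After a finite \'etale cover, the period map goes to the quotient of the period domain by a torsion-free arithmetic group.

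By \cite[Theorem 1.1]{BBT}, the period map is a dominant algebraic morphism followed by a closed analytic immersion. Period maps decrease distances from the Poincar\'e metric to a multiple of the Hodge metric \cite{GS}, so this morphism is hyperbolic. It is therefore constant on the general fiber of $c$. Then $N$ fixes a point of the period domain, and $\varrho(N)$ is finite. This contradicts strong irreducibility. \qed

\section{Two-step nilpotent monodromy along the fibers}\label{end}
Let $c:U\to S$ be as in Lemma \ref{red}. Let $F$ be the fiber over a point that is generic over a countable algebraically closed field of definition.

\begin{lem}\label{nomodel}
Let $F'$ be a finite \'etale cover of $F$. Let $Y$ be a positive-dimensional normal variety, finite over a semi-abelian variety, and let $\Delta,Z\subset Y$ be as in Theorem \ref{C} with $S$ a point. Then there is no dominant morphism $p:F'\to Y$ such that all components of $p^*\Delta$ on $F'\setminus p^{-1}(Z)$ have multiplicity at least two.
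\end{lem}

\begin{proof}
Under a suitable field isomorphism $\C\simeq\ol{\C(S)}$, the variety $F$ becomes the geometric generic fiber of $c$. So, after shrinking $S$, all the data spread out over a finite \'etale cover $S'\to S$. We obtain a finite \'etale cover $U'$ of $U$ and a dominant $S'$-morphism $U'\to Y'$, where $Y'\to S'$ satisfies the hypotheses of Theorem \ref{C}.

By the multiplicity condition, discs in $U'$ map to admissible discs. Since $U'\to S'$ is hyperbolic, a concentric subdisc of locally uniform radius stays over the ball $\bB$ of Theorem \ref{C}. That theorem therefore shows that $U'\to Y'$ is hyperbolic. As $\dim Y'>\dim S$, this contradicts Lemma \ref{red}.
\end{proof}

\begin{prop}\label{exact}
The quasi-Albanese map of every finite \'etale cover $F'$ of $F$ is $\pi_1$-exact.
\end{prop}

\begin{proof}
Factor the quasi-Albanese map as a dominant morphism $F'\to Y$ with connected general fibers, with $Y$ normal, followed by a finite morphism. By Theorem \ref{kawamata} and Lemma \ref{nomodel} with $\Delta=\varnothing$, the variety $Y$ is semi-abelian. By the universal property, it is the quasi-Albanese variety.

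It remains to show that every dominant morphism $p:F'\to A$ to a semi-abelian variety with connected general fibers is $\pi_1$-exact. As in \cite[\S4]{CDY3}, we use induction on $\dim A$. The case $A=0$ is clear, and $p_*$ is always surjective.

Let $\Delta$ be the union of the prime divisors of $A$ that are not dominated by any reduced component of their pullback. Let $Z$ be the closure of the union of the images of those components of $p^{-1}(\Delta)$ that dominate no divisor. If $\Delta$ had finite stabilizer, then $A\setminus\Delta$ would be of log general type \cite[Proposition 5.6.21]{NW}, contrary to Lemma \ref{nomodel}. So the connected stabilizer $B$ of $\Delta$ is nonzero.

A general coset $B_t$ misses $\Delta$. Outside a subset of codimension two in $B_t$, every fiber of $p^{-1}(B_t)\to B_t$ contains a point where this map is smooth. By Nori's lemma \cite[Lemma 1.5]{Nor}, the map is $\pi_1$-exact. By induction, so is $F'\to A/B$. An element of $\ker p_*$ therefore comes from $\pi_1(p^{-1}(B_t))$. Since $\pi_1(B)\to\pi_1(A)$ is injective, it comes from a general fiber of $p$.
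\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Assertion (i) is Lemma \ref{red}, and (iii) is Proposition \ref{exact}. Since $c$ is a topological fiber bundle, it suffices to prove (ii) for the fiber $F$ fixed above.

Apply Theorem \ref{D} to the quotient of the Zariski closure of $\varrho$ by its solvable radical. It shows that $\varrho(\pi_1(F))$ is virtually solvable. Choose a finite \'etale cover $F'$ of $F$ for which the Zariski closure $H$ of $\varrho(\pi_1(F'))$ is connected and solvable.

Suppose that $H$ is not nilpotent. Then a maximal torus acts nontrivially on the abelianized unipotent radical, so $H$ maps onto the affine group $\C\rtimes\C^*$. This gives a character $\chi$ of $\pi_1(F')$ of infinite order with $H^1(F',\C_\chi)\ne0$. Virtually abelian groups have no such characters, so the orbifold curve given by Theorem \ref{arapura} is hyperbolic. Hence a finite \'etale cover of $F'$ dominates a smooth curve with $b_1\ge3$. The quasi-Albanese map of this cover is not dominant, which contradicts Proposition \ref{exact}.

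Thus $H$ is nilpotent. By Proposition \ref{exact} and Theorem \ref{cdhp}, $\varrho(\pi_1(F'))$ is $2$-step nilpotent.

If $X$ is projective, then $F'$ is projective with surjective Albanese map. In that case every torsion-free nilpotent quotient of $\pi_1(F')$ is abelian \cite{Cam95}. So the finitely generated nilpotent group $\varrho(\pi_1(F'))$ is virtually abelian.
\end{proof}

\begin{thebibliography}{CDHP26}
\bibitem[Ara97]{Ara} D. Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. 6 (1997).
\bibitem[ACM13]{ACM} E. Artal Bartolo, J. I. Cogolludo-Agust\'in, D. Matei, \emph{Characteristic varieties of quasi-projective manifolds and orbifolds}, Geom. Topol. 17 (2013).
\bibitem[Ax71]{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).
\bibitem[BBT23]{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023).
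\bibitem[BP10]{BP} D. Bertrand, A. Pillay, \emph{A Lindemann--Weierstrass theorem for semi-abelian varieties over function fields}, J. Amer. Math. Soc. 23 (2010).
\bibitem[CDY25a]{CDY2} B. Cadorel, Y. Deng, K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties (II): via non-abelian Hodge theories}, arXiv:2512.15367.
\bibitem[CDY25b]{CDY3} B. Cadorel, Y. Deng, K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties (III): applications}, arXiv:2512.20360.
\bibitem[Cam95]{Cam95} F. Campana, \emph{Remarques sur les groupes de K\"ahler nilpotents}, Ann. Sci. \'Ec. Norm. Sup. 28 (1995).
\bibitem[Cam04]{Cam04} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).
\bibitem[CDHP26]{CDHP} J. Cao, Y. Deng, C. D. Hacon, M. P\u aun, \emph{Two-step nilpotent monodromy of local systems on special varieties}, arXiv:2603.14539.
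\bibitem[Del74]{Del} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem[Dri12]{Dri} V. Drinfeld, \emph{On a conjecture of Deligne}, Mosc. Math. J. 12 (2012).
\bibitem[EG18]{EG} H. Esnault, M. Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).
\bibitem[EK23]{EK} H. Esnault, M. Kerz, \emph{Local systems with quasi-unipotent monodromy at infinity are dense}, Israel J. Math. 257 (2023).
\bibitem[GS69]{GS} P. Griffiths, W. Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. 123 (1969).
\bibitem[GZ07]{GZ} V. Guedj, A. Zeriahi, \emph{The weighted Monge--Amp\`ere energy of quasiplurisubharmonic functions}, J. Funct. Anal. 250 (2007).
\bibitem[JL26]{JL} T. Jiang, J. Li, \emph{Virtual two-step nilpotency of the fundamental groups of special quasi-K\"ahler manifolds}, arXiv:2611.14283.
\bibitem[Kaw81]{Kaw} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).
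\bibitem[Moc02]{Moc02} T. Mochizuki, \emph{Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure}, J. Differential Geom. 62 (2002).
\bibitem[Moc07]{Moc07} T. Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. 185 (2007).
\bibitem[NW14]{NW} J. Noguchi, J. Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Springer, 2014.
\bibitem[NWY08]{NWY} J. Noguchi, J. Winkelmann, K. Yamanoi, \emph{The second main theorem for holomorphic curves into semi-abelian varieties II}, Forum Math. 20 (2008).
\bibitem[Nor83]{Nor} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ec. Norm. Sup. 16 (1983).
\bibitem[OAI26a]{OAI1} OpenAI, \emph{The abelianity conjecture for special compact K\"ahler manifolds}, preprint, github.com/openai/math, 2026.
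\bibitem[OAI26b]{OAI2} OpenAI, \emph{Two-step monodromy of special quasi-projective varieties}, preprint, github.com/openai/math, 2026.
\bibitem[PR26]{PR} S. Polevoy, V. Rogov, \emph{An affine surface with 3-step nilpotent fundamental group}, arXiv:2611.27475.
\bibitem[Rag72]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem[Roy74]{Roy} H. L. Royden, \emph{The extension of regular holomorphic maps}, Proc. Amer. Math. Soc. 43 (1974).
\bibitem[Sim92]{Sim} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[Yam04]{Yam04} K. Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. 16 (2004).
\bibitem[Yam10]{Yam10} K. Yamanoi, \emph{On fundamental groups of algebraic varieties and value distribution theory}, Ann. Inst. Fourier 60 (2010).
\bibitem[Yam23]{Yam23} K. Yamanoi, \emph{Bloch's principle for holomorphic maps into subvarieties of semi-abelian varieties}, arXiv:2304.05715.
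\bibitem[Zuo96]{Zuo} K. Zuo, \emph{Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact K\"ahler manifolds}, J. Reine Angew. Math. 472 (1996).
\end{thebibliography}
\end{document}
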